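# Historical superprocess approximations for population models with interactive branching rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the genealogy of a trait-structured birth and death process whose ecological interactions act on the leading order of the demographic rates. The speed at which an individual reproduces and dies may depend on its lineage and on the present and past states of the population. We prove that the historical particle process converges, in large population, to a nonlinear historical superprocess with interactive branching rate and interactive trait diffusion. This extends a theorem of Méléard and Tran, in which only the growth rate is interactive. The main point is uniqueness for the limiting martingale problem. It holds in every dimension, for smooth interactions of any strength and without delay. We obtain it by reading each lineage on its own clock and rebuilding the population from a noise whose law does not depend on the interaction.

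## 1 Introduction

The pace at which generations follow one another governs both genetic drift and the accumulation of mutations. This pace is itself an ecological quantity: crowding changes the turnover of individuals, and it does so differently for different traits. The aim of this paper is to carry such a feedback into the large population limit of genealogies.

We start from the model of Méléard and Tran [16]. An individual has weight $1/n$ and is labelled by its lineage $y$, the path formed by the traits of its ancestors in $\mathbb R^d$. It gives birth at rate $nr+b$ and dies at rate $nr+D$, and mutation steps have variance of order $1/n$. Theorem 3.3 of [16] gives convergence to a nonlinear version of the historical superprocess of Dawson and Perkins [5] when only $D$ depends on the population. In the limit, $b-D$ is a drift. Dawson's Girsanov transformation [3] removes it and leaves a process with the branching property.

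We prove that convergence persists when the allometric function $r$ also depends on the population $X$ (Theorem 3.2). A basic example is
$$r(t,y,X)=R_0\Big(y_t,\int U(y_t-y'_t)\,X_t(dy')\Big),$$
with $U$ a Gaussian kernel and $R_0\in C^2_b$ bounded away from zero. The interaction now enters the quadratic variation, so no equivalent change of measure can remove it.

To prove uniqueness, we give each lineage the clock $\int_0^t r\,ds$. Read on these clocks, the branching noise of any solution has one and the same law. We build an Euler scheme from this noise alone and show that it converges to the given solution. The difficulty is that a lag $h$ between clocks creates a discrepancy of order $\sqrt h$ between populations, which is too large for Gronwall's lemma. We show that this discrepancy is almost centered and decorrelates in a time of order $h$. The lag then needs a time of order at least $1/\log(1/h)$ to double, simultaneously for all lineages, and this is enough.

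Kliem [12] repaired the compact containment argument of [16] and extended it to Polish trait spaces, still with $r$ independent of the population. Kliem and Winter [13] proved tightness for related phylogenies. Uniqueness with interactive motion is due to Perkins [17] and to Donnelly and Kurtz [8]. Less is known for interactive branching. Perkins [18] changes the masses of the particles. This requires the rate to be an Itô process driven by the motion of the lineage, which allows time-averaged interactions but not the example above. Athreya, Barlow, Bass and Perkins [1] treat finitely many types. Ji, Xiong and Yang [11] treat a special class of rates, piecewise constant in space, in dimension one. Etheridge, Kurtz, Letter, Ralph and Tsui [9] consider density-dependent rates like ours and obtain superprocess limits along subsequences.

The closest work is that of Delmas and Dhersin [6], who prove existence through an approximating scheme on the Brownian snake. The idea of changing the branching rate by changing time along lineages comes from there and from Dhersin and Serlet [7]. To our knowledge, the uniqueness proved here is new. Kurtz [14, Example 3.8] points out the lack of pathwise uniqueness results even for finitely many coupled Brownian clocks. Our averaging estimates are in the spirit of Davie [2] and Lê [15].

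Section 2 describes the particle system and gives examples. Section 3 states the convergence theorem, proves tightness and identifies the limiting values. Uniqueness is proved in Section 4, with a deterministic estimate postponed to the appendix.

**Notation.** We write $\mathbb D=\mathbb D(\mathbb R_+,\mathbb R^d)$, with the Skorokhod topology, and $\mathcal C$ for the subspace of continuous paths, with canonical filtration $(\mathcal C_t)$. The path $y$ stopped at $t$ is $y^t$. The path $(y|t|w)$ equals $y_u$ for $u<t$ and $w_{u-t}$ for $u\ge t$, a point being identified with a constant path. The space $\mathcal M_F(E)$ of finite measures on $E$ carries the weak topology. Constants $c,C>0$ may change from line to line.

## 2 The historical particle system

### 2.1 Lineages and their environment

At time $t$ each individual carries a piecewise constant path $y\in\mathbb D$ stopped at $t$, where $y_s$ is the trait of its ancestor alive at time $s$. The population is $X^n_t=\frac1n\sum_i\delta_{y^i}$, the sum running over living individuals.

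Individuals perceive the population through a family of observables. Let $\pi$ be a probability measure on a standard Borel space. Let $f_\iota(x)$ be jointly Borel, with each $f_\iota$ in the unit ball of $C_b^2(\mathbb R^d)$. We regard $f$ as a map from $\mathbb R^d$ to $H=L^2(\pi)$ and set
$$\xi_t=\int f(y_t)\,X_t(dy)\in H .$$
The past is weighted by a probability measure $\nu$ on $\mathbb R_+$, which may have atoms, in particular at $0$. For a path $x$, put $\Theta_tx(s)=x_{(t-s)^+}$. Then $\Theta_t(y,\xi)$ belongs to the Hilbert space $\mathbb H=L^2(\nu;\mathbb R^d\times H)$. Let $\mathbb H_N$ be the set of elements of $\mathbb H$ whose second component has norm at most $N$.

### 2.2 Population dynamics

**Reproduction.** An individual with lineage $y$ gives birth at rate $nr(t,y,X^n)+b(t,y,X^n)$. The offspring has lineage $(y|t|y_t+x)$, where $x$ has law
$$K^n=(1-p)\delta_0+p\,\mathcal N(0,\sigma^2\mathrm{Id}/n).$$

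**Death.** The same individual dies at rate $nr(t,y,X^n)+D(t,y,X^n)$.

We set $a=p\sigma^2$ and $\gamma=b-D$. All rates at time $t$ are Borel functions of $(t,y^t,X^t)$.

**Assumption 2.1.** The following holds on every bounded time interval, with data that may depend on the interval.

(i) We have $0\le b\le\bar B$ and $0\le D(t,y,X)\le C(1+\sup_{s\le t}\langle X_s,1\rangle)$. For each $t$, both functions are continuous in $(y,X)$ at every point of $\mathcal C\times C(\mathbb R_+,\mathcal M_F(\mathcal C))$.

(ii) We have
$$r(t,y,X)=R\big(t,\Theta_t(y,\xi)\big),\qquad 0<\underline R\le R\le\bar R,$$
where $R(t,\cdot)$ is Fréchet differentiable on $\mathbb H$. For every $N$ there are a constant $L$ and a nondecreasing function $\beta$ such that, on $\mathbb H_N$, $|\nabla R|\le L$ and
$$|R(t,z)-R(s,z')|+|\nabla R(t,z)-\nabla R(s,z')|\le L|z-z'|+|\beta(t)-\beta(s)|.$$

By dominated convergence, $r$ has the continuity property stated in (i).

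### 2.3 Construction and martingale properties

The process is built event by event by thinning a Poisson point measure, as in [10, 16]. It does not explode, since the number of births is dominated by a Yule process. Write $K^n_t\varphi(y)=\int\varphi(y|t|y_t+x)K^n(dx)$.

**Proposition 2.2.** *Suppose that the initial masses are bounded by a constant.*

*(i) For all $T$ and $j$, $\ \sup_n\mathbb E\big(\sup_{t\le T}\langle X^n_t,1\rangle^j\big)<\infty$.*

*(ii) For bounded Borel $\varphi$, the process*
$$\langle X^n_t,\varphi\rangle-\langle X^n_0,\varphi\rangle-\int_0^t\big\langle X^n_s,(nr+b)(K_s^n\varphi-\varphi)+\gamma\varphi\big\rangle ds\tag{2.1}$$
*is a square integrable martingale with predictable bracket*
$$\frac1n\int_0^t\big\langle X^n_s,(nr+b)K^n_s(\varphi^2)+(nr+D)\varphi^2\big\rangle ds.\tag{2.2}$$

*Proof.* Let $x_t=\langle X^n_t,1\rangle$. In the compensator of $x_t^j$, the two terms containing $nr$ form a second difference, and the term containing $D$ is nonpositive. Hence $e^{-Ct}(1+x_t^j)$ is a supermartingale on $[0,T]$, with $C$ independent of $n$. This gives $\mathbb P(\sup_{t\le T}x_t>N)\le CN^{-j}$ for every integer $j\ge2$, and (i) follows. Part (ii) is the compensation formula. ∎

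### 2.4 Examples

The competitive death rates of [16], and its bounded continuous birth rates, satisfy Assumption 2.1(i). We give examples for (ii).

**Density-dependent turnover.** Let $U(x)=\int e^{i\zeta\cdot x}\mu(d\zeta)$ be real, with $\int(1+|\zeta|^4)|\mu|(d\zeta)<\infty$. This covers Gaussian kernels and smooth compactly supported ones. Take as observables constant multiples of $\cos(\zeta\cdot x)/(1+|\zeta|^2)$ and $\sin(\zeta\cdot x)/(1+|\zeta|^2)$, with $\pi$ proportional to $(1+|\zeta|^2)^2|\mu|(d\zeta)$. The addition formulas give $U(x-x')=\langle \tilde f(x),f(x')\rangle_H$, where $\tilde f$ is bounded and has a bounded Lipschitz derivative. The example of the introduction therefore satisfies the assumption with $\nu=\delta_0$.

**Grazing with memory.** One may replace the present density in this example by $\int\nu_1(ds)\int U(y_t-y'_t)X_{(t-s)^+}(dy')$, for any finite measure $\nu_1$. It suffices to take $\nu$ proportional to $\delta_0+\nu_1$. The turnover then depends on how much the location has been exploited in the past.

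**Ancestral effects.** The function $R_0\in C_b^2$ may also depend on the variable used in [16], which for $t\le T$ reads
$$\int_{[0,t]}y_{t-s}\,\nu_r(ds)=\int_{[0,T]}\Theta_ty(s)\,\nu_r(ds)-\nu_r((t,T])\,\Theta_ty(T).$$
Suppose that the initial traits lie in a fixed bounded set. The factor $\Theta_ty(T)=y_0$ can then be smoothly truncated, and the assumption holds with $\beta(t)=C\nu_r([0,t])$.

## 3 The historical superprocess limit

Our test functions are
$$\varphi(y)=g(y_{t_1},\dots,y_{t_l}),\qquad g\in C_b^3,\tag{3.1}$$
and we set $\widetilde\Delta\varphi(t,y)=\Delta_x\varphi(y|t|x)\big|_{x=y_t}$. Let $\bar X_0$ be a finite measure carried by constant paths.

**Definition 3.1.** A continuous adapted $\mathcal M_F(\mathcal C)$-valued process $X$ solves the martingale problem (MP) if $X_0=\bar X_0$, each $X_t$ is carried by paths stopped at $t$, and for every $\varphi$ of the form (3.1),
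$$M^\varphi_t=\langle X_t,\varphi\rangle-\langle X_0,\varphi\rangle-\int_0^t\Big\langle X_s,\frac a2\,r(s,\cdot,X)\widetilde\Delta\varphi(s,\cdot)+\gamma(s,\cdot,X)\varphi\Big\rangle ds\tag{3.2}$$
is a continuous local martingale with
$$\langle M^\varphi\rangle_t=\int_0^t\big\langle X_s,2r(s,\cdot,X)\varphi^2\big\rangle ds.\tag{3.3}$$

### 3.1 Main convergence result

**Theorem 3.2.** *Let Assumption 2.1 hold and let $X^n_0\to\bar X_0$ in probability. Then (MP) has a solution $\bar X$, which is unique in law, and $X^n$ converges in law to $\bar X$ in $\mathbb D(\mathbb R_+,\mathcal M_F(\mathbb D))$. The processes $M^\varphi$ are square integrable martingales.*

**Remark 3.3.** We require one more derivative of $R$ than [16], where $R$ is Lipschitz and does not depend on the population. This derivative is used only for uniqueness. The proof also uses that the same function $r$ appears in (3.2) and (3.3), as it must here because mutations occur at births. We make no claim about models in which the branching rate and the speed of the motion are unrelated.

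Changing $X^n_0$ on events of vanishing probability, we may assume that the initial masses are bounded.

### 3.2 Tightness of $(X^n)$

A sequence is called C-tight if it is tight and all its limit points are continuous processes.

**Proposition 3.4.** *The sequence $(X^n)$ is C-tight, and its limit points take values in $\mathcal M_F(\mathcal C)$.*

*Proof.* We work on a fixed interval $[0,T]$.

**Step 1.** We first control the oscillations of the lineages. Fix $s\le T$, positive numbers $\delta,\varepsilon,\lambda$, and a signed coordinate vector $\theta$. Let $\varsigma(y)$ be the minimum of $s+\delta$ and the first time $t\geq s$ at which $\theta\cdot(y_t-y_s)>\varepsilon$. For $t\ge s$ put
$$F_t(y)=\exp\big(\lambda\theta\cdot(y_{t\wedge\varsigma}-y_s)-C\lambda^2(t\wedge\varsigma-s)\big).$$
We choose $C$ so that $(n\bar R+\bar B)(e^{\lambda^2\sigma^2/2n}-1)\le C\lambda^2$ whenever $n\ge\lambda^2$. By compensation, $e^{-\bar Bt}\langle X^n_t,F_t\rangle$ is then a nonnegative supermartingale. The maximal inequality gives
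$$\mathbb P\Big(\sup_{t\le T}X^n_t\Big(\sup_{s\le u\le s+\delta}\theta\cdot(y_u-y_s)>\varepsilon\Big)>\eta\Big)\le\frac C\eta\,e^{-\lambda\varepsilon+C\lambda^2\delta}.\tag{3.4}$$

**Step 2.** Consider the image of $X^n$ under $y\mapsto(y_{i\delta})_{0\le i\le\lceil T/\delta\rceil}$. By [19, Theorem II.4.1], these images are C-tight under two conditions. Their mass outside large compact sets must be small in probability, uniformly in time and in $n$. Their integrals against each function of a separating class of bounded continuous functions containing $1$ must be C-tight.

The first condition follows from the convergence of $X^n_0$ and from (3.4) on the window $[0,T]$, with $\lambda=1$ and $\varepsilon$ large. For the second, Taylor's formula gives, for $\varphi$ as in (3.1) and uniformly in $t$ and $y=y^t$,
$$n(K^n_t\varphi-\varphi)(y)=\tfrac a2\widetilde\Delta\varphi(t,y)+O(n^{-1/2}).\tag{3.5}$$
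The drift in (2.1) and the bracket (2.2) therefore have derivatives bounded by $C(1+\sup_{t\le T}\langle X^n_t,1\rangle^2)$. The jumps are $O(1/n)$. Proposition 2.2 and the Aldous–Rebolledo criterion give C-tightness.

**Step 3.** Let $X^{n,\delta}$ be the image of $X^n$ under linear interpolation on this grid, with paths kept constant after the last grid point. By Step 2 it is C-tight with values in $\mathcal M_F(\mathcal C)$. Apply (3.4) to all grid intervals and all $\theta$, with $\lambda=\delta^{-1/2}$ and $\eta=\delta^2$. For $n\ge1/\delta$, outside an event of probability $C\delta^{-3}e^{-\varepsilon/\sqrt\delta}$, the Prohorov distance between $X^n_t$ and $X^{n,\delta}_t$ is at most $C(\varepsilon+\delta)$ for all $t\le T$. Thus $(X^n)$ is asymptotically as close as we wish to a C-tight sequence with values in the closed set $\mathcal M_F(\mathcal C)$. The result follows. ∎

### 3.3 Identification of the limiting values

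The following proposition is proved in Section 4.

**Proposition 3.5.** *Under Assumption 2.1, any two solutions of (MP) have the same law.*

*Proof of Theorem 3.2.* Take a subsequence converging to a process $X$, almost surely after a Skorokhod representation. By Proposition 3.4, $X$ is continuous with values in $\mathcal M_F(\mathcal C)$, so $X^n_s\to X_s$ for every $s$. Consequently $\langle X^n_s,F_n\rangle\to\langle X_s,F\rangle$ for all uniformly bounded $F_n$ such that $F_n(y^n)\to F(y)$ whenever $y^n\to y\in\mathcal C$.

Taking $F_n=F=|y_u-y_s|\wedge1$ with $u>s$ shows that $X_s$ is carried by paths stopped at $s$. By (3.5), the continuity of the rates and dominated convergence in $s$, the expressions (2.1) and (2.2) converge to (3.2) and (3.3). They are bounded in every $L^j$ by Proposition 2.2. Hence the martingale property passes to the limit, both for (2.1) and for its square minus (2.2). Every limit point thus solves (MP), with square integrable martingales, and Proposition 3.5 concludes the proof. ∎

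## 4 Reconstruction of the genealogies from their clocks

Fix an integer $T\ge2$ and set $A=\bar RT$ and $T^*=A/\underline R+3$. We show that (MP) on $[0,T^*]$ determines the law of $X$ on $[0,T-1]$.

Let $X$ be a solution in a filtration $(\mathcal F_t)$ satisfying the usual conditions. By (3.3), the $M^\varphi$ extend to an orthogonal local martingale measure $M$. We write
$$M_t(\psi)=\int_0^t\!\!\int\psi_u(y)\,M(du,dy),\qquad M(\psi)=M_{T^*}(\psi),\qquad r_u=r(u,y,X),\qquad m=\langle\bar X_0,1\rangle.$$

### 4.1 Reduction to the neutral case and calculus along lineages

We first remove $\gamma$, following [3]. Let $\mathcal Z$ be the stochastic exponential of $-M_t(\gamma/2r)$, and let $T_N$ be the first time the mass reaches $N$. The process $\mathcal Z$ stopped at $T_N$ is a martingale by Novikov's criterion. Under the measure it defines, the stopped mass is a nonnegative martingale. Hence $\mathbb E(\mathcal Z_{T^*}\mathbf 1_{T_N>T^*})\ge1-m/N$, and so $\mathbb E\mathcal Z_{T^*}=1$.

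Under $\mathbb Q=\mathcal Z_{T^*}\mathbb P$, the process $X$ solves (MP) with $\gamma=0$. The inverse density $1/\mathcal Z_{T-1}$ is the stochastic exponential of the integral of $\gamma/2r$ against the new martingale measure. The $\mathbb Q$-law of $X$ on $[0,T-1]$ determines its joint law with this density, and therefore determines its $\mathbb P$-law.

**From now on $\gamma=0$.** We assume $m>0$, since otherwise $X=0$. By Itô's formula, $\exp(\langle X_t,1\rangle/(1+\bar Rt))$ is a supermartingale. The mass is therefore a martingale bounded in every $L^j$, and by Jensen's inequality, for some $c>0$,
$$\mathbb E\exp\Big(c\int_0^{T^*}\langle X_u,1\rangle du\Big)<\infty.\tag{4.1}$$

On $\Omega\times\mathcal C$ we use the filtration $\hat{\mathcal F}_t=\mathcal F_t\otimes\mathcal C_t$, the Campbell measure and the clock
$$\hat{\mathbb P}(d\omega,dy)=m^{-1}\mathbb P(d\omega)X_{T^*}(dy),\qquad \tau_t=\int_0^tr_u\,du .$$
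Predictability refers to $(\hat{\mathcal F}_t)$. The next lemma adapts the historical calculus of [18, 19] and the modulus of continuity of [4] to a random rate.

**Lemma 4.1.** *(i) If $\Psi$ is bounded and $\hat{\mathcal F}_s$-measurable, then $(\langle X_t,\Psi\rangle)_{t\ge s}$ is a continuous martingale, and $m\hat{\mathbb E}\Psi=\mathbb E\langle X_s,\Psi\rangle$. For $B\in\hat{\mathcal F}_s$, the process $(X_t(B))_{t\geq s}$ is absorbed at $0$, and*
$$\mathbb P\big(X_t(B)>0\text{ for some }t\in[s+h,T^*]\big)\le\frac{m\,\hat{\mathbb P}(B)}{\underline R\,h}.\tag{4.2}$$

*(ii) Under $\hat{\mathbb P}$, $y-y_0$ is a continuous martingale with bracket $a\tau_t\,\mathrm{Id}$.*

*(iii) Let $W$ be predictable on $[s,T^*]$, with $W_s$ bounded. Suppose that for each $t$, $\hat{\mathbb P}$-a.s., $W_t=W_s+\int_s^t\eta_u\cdot dy_u+\int_s^t\zeta_u\,du$, where $\eta$ and $\zeta$ are predictable and in $L^2(\hat{\mathbb P}\otimes du)$. Then for each $t$, a.s.,*
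$$\langle X_t,W_t\rangle=\langle X_s,W_s\rangle+M_t(W\mathbf 1_{u>s})+\int_s^t\langle X_u,\zeta_u\rangle du.$$

*(iv) There is an a.s. finite $N^*$ such that, for all $u\le T^*$, we have $\langle X_u,1\rangle\le N^*$ and, for $X_u$-a.e. $y$,*
$$|y_t-y_s|+|\xi_t-\xi_s|\le N^*|t-s|^{1/3}\qquad(s,t\le T^*).$$

*Proof.* For $\varphi$ as in (3.1) and $\Psi$ as in (i), we have a.s., for all $t\ge s$,
$$\langle X_t,\Psi\varphi\rangle=\langle X_s,\Psi\varphi\rangle+M_t(\Psi\varphi\mathbf 1_{u>s})+\int_s^t\big\langle X_u,\tfrac a2r_u\Psi\widetilde\Delta\varphi\big\rangle du.\tag{4.3}$$
Indeed, this is (MP) when $\Psi$ is the indicator of an event of $\mathcal F_s$ times a test function involving only times up to $s$. A monotone class argument and Doob's inequality give the general case.

Taking $\varphi=1$ proves (i), except for (4.2). The bracket of $X_t(B)$ grows at rate at least $2\underline RX_t(B)$. Hence $\exp\big(-X_t(B)/(\underline R(s+h-t)+\varepsilon)\big)$ is a submartingale on $[s,s+h]$. Letting $\varepsilon\to0$ gives $\mathbb P(X_{s+h}(B)=0)\ge\mathbb E\exp(-X_s(B)/\underline Rh)$, which implies (4.2).

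Taking expectations in (4.3) shows that $g(y_t)-\frac a2\int_0^tr_u\Delta g(y_u)du$ is a $\hat{\mathbb P}$-martingale for all $g\in C_b^3$. This gives (ii).

For (iii), both sides of the identity are linear in $(W_s,\eta,\zeta)$. By (i) and (ii) they are continuous from $L^2$ to $L^1(\mathbb P)$, so it suffices to treat elementary integrands. For $\zeta=\Psi\mathbf 1_{(s_1,s_2]}$, use (4.3) with $\varphi=1$ and integrate by parts. For an elementary $\eta$, use (4.3) with smooth truncations of a coordinate of $y_{s_2}-y_{s_1}$.

We turn to (iv). By (iii),
$$\xi_t=\xi_0+\int_0^t\big\langle X_u,\tfrac a2r_u\Delta f(y_u)\big\rangle du+M_t(f(y_u)).\tag{4.4}$$
The Burkholder inequality and Kolmogorov's criterion give the bound on $\xi$. By (ii), the $\hat{\mathbb P}$-probability that $y$ oscillates by more than $2^{-k/3}$ on a given dyadic interval $J$ of length $2^{-k}$ is at most $C\exp(-c2^{k/3})$. Apply (4.2) and the Borel–Cantelli lemma. Almost surely, for all large $k$ and all such $J$, these paths have zero $X_u$-mass whenever $u\ge\sup J+2^{-k}$.

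Now let $s<t\le u$ with $t-s\le2^{-k}$, and set $p_j=2^{-j}(\lfloor2^jt\rfloor-1)^+$. Then $p_k\le s$ and $p_j\uparrow t$. Moreover $[p_{j-1},p_j]$ consists of at most two dyadic intervals of length $2^{-j}$, which end no later than $t-2^{-j}$. Summing over $j>k$ gives $|y_t-y_s|\le C2^{-k/3}$ for large $k$. Since $y$ is constant after $u$, this proves (iv). ∎

### 4.2 The noise in intrinsic time

Let $w_\alpha=y(\tau^{-1}(\alpha\wedge A))$ be the lineage read on its own clock. By Lemma 4.1(ii) and Lévy's theorem, under $\hat{\mathbb P}$ it is a Brownian motion on $[0,A]$ with covariance $a\,\mathrm{Id}$, in the time-changed filtration.

Let $\mathcal A$ be the space of bounded deterministic Borel functions $g$ on $\mathbb R_+\times\mathcal C$ which satisfy $g(\alpha,w)=g(\alpha,w^\alpha)$ and vanish for $\alpha>A$. For $g\in\mathcal A$ set
$$\mathsf M(g)=M\big(g(\tau_u,w)\big),\qquad\Lambda(g)=\int_0^{T^*}\langle X_u,r_u\,g(\tau_u,w)\rangle du.$$
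Let $\Gamma g(\alpha,w)$ be the expectation of $\int_\alpha^\infty g(\alpha',\tilde w)d\alpha'$, where $\tilde w$ continues $w^\alpha$ as such a Brownian motion. Then $\Gamma$ maps $\mathcal A$ to itself and has norm at most $A$.

The martingale closed by $\int_0^Ag(\alpha,w)d\alpha$ is, up to its initial value, a stochastic integral against $w$. By the strong Markov property, its value at $\tau_t$ is $\Gamma g(\tau_t,w)+\int_0^tr_ug(\tau_u,w)du$. After the time change, Lemma 4.1(iii) therefore applies to $W_t=\Gamma g(\tau_t,w)$. Since $W_{T^*}=0$, we get
$$\Lambda(g)=\langle\bar X_0,\Gamma g(0,\cdot)\rangle+\mathsf M(\Gamma g).\tag{4.5}$$

For a stopping time $\varrho\le A$ of $(\mathcal C_\alpha)$, let $\mathcal A_\varrho$ consist of the $g\in\mathcal A$ that vanish when $\alpha>\varrho(w)$. It is a closed subalgebra, stable under $\Gamma$. Let $\mathcal H_\varrho$ be the completed $\sigma$-field generated by the $\mathsf M(g)$, $g\in\mathcal A_\varrho$. By (4.5), $\Lambda(g)$ is $\mathcal H_\varrho$-measurable for these $g$.

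**Lemma 4.2.** *(i) The law of $(\mathsf M(g))_{g\in\mathcal A}$ is the same for all solutions.*

*(ii) Let $\psi\in L^2(\hat{\mathbb P}\otimes du)$ be predictable and vanish on $\{u\le s\}\cup\{\tau_u\le\varrho(w)\}$. Then*
$$\mathbb E\big(M(\psi)\mid\mathcal F_s\vee\mathcal H_\varrho\big)=0 .$$
*If $\psi$ is bounded, then $\mathcal E(\psi)=\exp\big(M(\psi)-\int_0^{T^*}\langle X_u,r_u\psi_u^2\rangle du\big)$ has conditional expectation at most $1$ given the same $\sigma$-field.*

*Proof.* Let $g\in\mathcal A_\varrho$ with $\|g\|_\infty\le1/(8A)$. The map $\phi\mapsto g+\Gamma(\phi^2)$ is a contraction of the ball of radius $2\|g\|_\infty$ in $\mathcal A_\varrho$. Let $\phi$ be its fixed point. By (4.5),
$$e^{\mathsf M(g)}=e^{\langle\bar X_0,\Gamma(\phi^2)(0,\cdot)\rangle}\,\mathcal E\big(\phi(\tau_u,w)\big).\tag{4.6}$$
When $\|g\|_\infty$ is small enough, (4.1) shows that the last factor is the terminal value of a square integrable exponential martingale. With $\varrho=A$, this determines the joint Laplace transform of any finite family of $\mathsf M(g)$ near the origin, and (i) follows.

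For (ii), let $F\in\mathcal F_s$. The exponential martingale above is a constant plus an integral against $M$ whose integrand vanishes on $\{\tau_u>\varrho(w)\}$. It is therefore orthogonal to $M(\mathbf 1_F\psi)=\mathbf 1_FM(\psi)$. Thus $\mathbb E(\mathbf 1_FM(\psi)e^{\mathsf M(g)})=0$ for all small $g\in\mathcal A_\varrho$. A finite signed measure on $\mathbb R^j$ whose Laplace transform exists and vanishes near the origin is zero. A monotone class argument gives the first assertion. For the second, apply the first to the exponential martingale of $\psi$ stopped when it exceeds a large level, and use Fatou's lemma. ∎

### 4.3 An Euler scheme for the clocks

Let $q\ge1$, $\kappa=2^{-6q}$ and $\mathbb T=\kappa\mathbb N\cap[0,T]$. From now on, $\lfloor\cdot\rfloor$ and $\lceil\cdot\rceil$ denote rounding to $\kappa\mathbb Z$. Sequences indexed by $\mathbb T$ are regarded as right-continuous step functions. Fix a countable set $H_0\subset H$ and a Borel map $[\cdot]:H\to H_0$ with $|[x]-x|\le\kappa$.

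For a deterministic $e\in H_0^{\mathbb T}$, define functions of $w$ by
$$\tau^e_0=0,\qquad y^e_t=w(\tau^e_t),\qquad\tau^e_{t+\kappa}=\tau^e_t+\kappa R\big(t,\Theta_t(y^e,e)\big).$$
Each $\tau^e_t\le A$ is a stopping time of $(\mathcal C_\alpha)$. The observables of the population cut at these times are
$$\xi^e_t=\xi_0+\Lambda\big(\tfrac a2\Delta f(w_\alpha)\mathbf 1_{\alpha\le\tau^e_t}\big)+\mathsf M\big(f(w_\alpha)\mathbf 1_{\alpha\le\tau^e_t}\big).\tag{4.7}$$
The $H$-valued integrals are defined in an orthonormal basis. By the stochastic Fubini theorem, their value at $\pi$-a.e. $\iota$ is the real integral built on $f_\iota$, which we call a coordinate. We also set
$$S^e_t=\tau^{-1}(\tau^e_t).$$
This is an $(\hat{\mathcal F}_u)$-stopping time, and $y^e_t=y(S^e_t)$. Formula (4.7) is (4.4) with the domain $\{u\le t\}$ replaced by $\{u\le S^e_t\}$.

All these quantities at time $t$ depend only on $(e_s)_{s<t}$. We can therefore define a random sequence $e'$ recursively by $e'_t=[\xi^{e'}_t]$. The substitution is legitimate because there are only countably many $e$. We write $\tau',y',\xi',S'$ for the values at $e=e'$. By (4.5), $e'$ is a fixed measurable function of the noise $\mathsf M$, and
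$$\{e'_s=e_s\text{ for all }s\le t\}=\{[\xi^e_s]=e_s\text{ for all }s\le t\}\in\mathcal H_{\tau^e_t}.\tag{4.8}$$

**Proposition 4.3.** *For every $N\ge m$ there are numbers $\varepsilon_q\to0$ and events $\Omega_q\subset\{N^*\le N\}$, with $\mathbb P(\Omega_q)\to\mathbb P(N^*\le N)$, on which the following holds. For all $t\in\mathbb T$, all $u\in[t,T^*]$ and $X_u$-a.e. $y$,*
$$|\xi'_t-\xi_t|\le\varepsilon_q\qquad\text{and}\qquad|S'_t-t|\le\varepsilon_q.$$

*Proof of Proposition 3.5.* Let $\varphi$ be of the form (3.1), and let $\chi$ be Lipschitz and vanish on $[T-1,\infty)$. Define $g^e\in\mathcal A$ by
$$g^e(\alpha,w)=\sum_{t\in\mathbb T,\ t<T}\mathbf 1_{\tau^e_t<\alpha\le\tau^e_{t+\kappa}}\ \frac{\chi(t)\,\varphi((y^e)^t)}{R(t,\Theta_t(y^e,e))}.$$
We work on $\Omega_q$ with $q$ large and consider $X_u$-a.e. $y$. If $u>T-\frac12$, then $S'_{T-1}<u$, so $g^{e'}(\tau_u,w)=0=\chi(u)$.

Suppose that $0<u\le T-\frac12$. The increments of $S'$ lie between $\kappa\underline R/\bar R$ and $\kappa\bar R/\underline R$. By Proposition 4.3, the grid point $t$ with $S'_t<u\le S'_{t+\kappa}$ exists and satisfies $|t-u|\le\varepsilon'_q$, for a deterministic $\varepsilon_q'\to0$. By the same proposition and Lemma 4.1(iv), $(y',e')$ is uniformly close to $(y,\xi)$ on $[0,t]$. Hence, uniformly in $u$ and $y$,
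$$|r_u\,g^{e'}(\tau_u,w)-\chi(u)\varphi(y)|\le o(1)+C\big(\beta(u+\varepsilon'_q)-\beta((u-\varepsilon'_q)^+)\big).$$
Integrate against $X_u(dy)du$. Since $N$ is arbitrary, we obtain
$$\Lambda(g^{e'})\longrightarrow\int_0^{T-1}\chi(u)\langle X_u,\varphi\rangle du\qquad\text{in probability as }q\to\infty.$$
The left side is a fixed measurable function of $\mathsf M$. By Lemma 4.2(i), the joint laws of the integrals on the right are the same for all solutions. As $X$ is continuous, they determine its law on $[0,T-1]$. Finally, $T$ was arbitrary. ∎

### 4.4 Convergence of the scheme

*Proof of Proposition 4.3.* Constants may depend on $N$, $T$ and the model, but not on $q$ or $k$. In Steps 1 to 4, $h=2^{-k}$ with $1\le k\le q$.

**Step 1.** We define events on which the lag at time $t\in\mathbb T$ is at most $h$. Let $G^e_{t,h}\in\mathcal F_{t+h}$ be the event that
$$\sup_{u\le t+h}\langle X_u,1\rangle\le N,\qquad X_{t+h}(S^e_t>t+h)=0,\qquad\int_0^{(t-h)^+}X_u(S^e_t<u)\,du=0,$$
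and let $G_{t,h}=G^{e'}_{t,h}$. By Lemma 4.1(i) and Fubini's theorem, on $G^e_{t,h}$ we have a.s.
$$\mathbf 1_{u\le t-h}\le\mathbf 1_{u\le S^e_t}\le\mathbf 1_{u\le t+h}\qquad X_u(dy)du\text{-a.e.},\tag{4.9}$$
and also $|S^e_t-t|\le h$, $\hat{\mathbb P}$-a.s. Absorption at $0$ further shows that, on $\{N^*\le N\}$, $G_{t,h}$ a.s. implies $G_{t,h'}$ for dyadic $h'\in[h,\frac12]$.

A stochastic integral vanishes a.s. on the event that its bracket vanishes. So on $G^e_{t,h}$, the integrals defining $\xi^e_s$ for $s\le t$ can be stopped at time $t+h$. Decompose according to the values of $(e'_s)_{s\le t}$, using (4.8). It follows that $G_{t,h}$ and $\mathbf 1_{G_{t,h}}(e'_s,\xi'_s)_{s\le t}$ are $\mathcal F_{t+h}$-measurable.

On $G_{t,h}$ we also have $y'_t=y(S'_t\wedge(t+h))$ for $X_u$-a.e. $y$, for all $u\ge t+h$. In Steps 2 to 4 we use this version of $y'_t$, for which $\mathbf 1_{G_{t,h}}y'_t$ is $\hat{\mathcal F}_{t+h}$-measurable.

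**Step 2.** We show that the discrepancy is almost centered. Let $(x,x')$ be a coordinate of $(\xi,\xi')$ or of $(y,y')$. Write $(\mathbf E,\mathcal G)$ for $(\mathbb E,\mathcal F)$ in the first case and for $(\hat{\mathbb E},\hat{\mathcal F})$ in the second. We claim that for $t\in\mathbb T$, $s=(t-h)^+$ and $\lambda\in\mathbb R$,
$$\mathbf E\big(\mathbf 1_{G_{t,h}}e^{\lambda(x'_t-x_t)}\mid\mathcal G_s\big)\le e^{Ch(|\lambda|+\lambda^2)}.\tag{4.10}$$
On $G_{t,h}$, the drift and the bracket of $x$ over $[s,t]$ are $O(h)$. The usual exponential supermartingale therefore gives this bound for $x_s-x_t$. By the Cauchy–Schwarz inequality, it remains to prove it for $x'_t-x_s$. We reveal the noise in the order prescribed by the scheme.

Consider first the coordinate $\iota$ of $\xi$. For $v\in\mathbb T$ put $\psi^{e,v}_u=\lambda f_\iota(y_u)\mathbf 1_{s<u\le S^e_v}$. Each of the two integrals in $\mathcal E(\psi^{e,v})$ is an integral over $\{u\le S^e_v\}$ minus its part before time $s$. Hence $\mathcal E(\psi^{e,v})$ is $\mathcal F_s\vee\mathcal H_{\tau^e_v}$-measurable. Moreover
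$$\mathcal E(\psi^{e,v+\kappa})=\mathcal E(\psi^{e,v})\,\mathcal E(\psi^{e,v+\kappa}-\psi^{e,v}),$$
and Lemma 4.2(ii) applies to the last factor with $\varrho=\tau^e_v$. Multiply by the indicator of the event (4.8) at time $v$ and sum over $(e_u)_{u\le v}$. Writing $\mathcal E'_v$ for the value of $\mathcal E(\psi^{e,v})$ at $e=e'$, we get
$$\mathbb E(\mathcal E'_{v+\kappa}\mid\mathcal F_s)\le\mathbb E(\mathcal E'_v\mid\mathcal F_s)\le\dots\le1.$$
By (4.4), (4.7) and (4.9), on $G_{t,h}$ we have $\lambda(x'_t-x_s)\le\log\mathcal E'_t+Ch(|\lambda|+\lambda^2)$. This gives the bound.

Consider next a coordinate $x$ of $y$. Let $\Psi\ge0$ be bounded and $\hat{\mathcal F}_s$-measurable. For $u\ge s$, with $\varsigma=S^e_v\vee s$, put
$$W^{e,v}_u=\Psi\exp\Big(\lambda(x_{u\wedge\varsigma}-x_s)-\frac{a\lambda^2}2(\tau_{u\wedge\varsigma}-\tau_s)\Big).$$
Lemma 4.1(iii) gives
$$\langle X_{T^*},W^{e,v+\kappa}_{T^*}\rangle-\langle X_{T^*},W^{e,v}_{T^*}\rangle=M\big((W^{e,v+\kappa}-W^{e,v})\mathbf 1_{u>s}\big).$$
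The integrand is square integrable and vanishes for $u\le S^e_v\vee s$. By Lemma 4.2(ii), the two nonnegative terms on the left have the same expectation on the event (4.8) at time $v$. Summing and iterating as before, we find $\hat{\mathbb E}W^{e',t}_{T^*}=\hat{\mathbb E}\Psi$. On $G_{t,h}$ we have $s\le S'_t\le t+h$, $\hat{\mathbb P}$-a.s., so that $\Psi e^{\lambda(x'_t-x_s)}\le e^{C\lambda^2h}W^{e',t}_{T^*}$. Since $\Psi$ is arbitrary, (4.10) is proved.

**Step 3.** We deduce estimates on all time scales between $h$ and $1/k$. For Hilbert-valued functions $z,z'$ and an interval $J=[u,v)$, define
$$V_J(z,z')=\sup_{u\le t\le v}|z_t-z_u|^2+\Big|\frac1h\int_J(z'_t-z_t)dt\Big|^2+\frac1{|J|}\int_J|z'_t-z_t|^2dt.\tag{4.11}$$
Write $\bar x_t=x_{\lfloor t\rfloor}$. For $t<0$, set $x_t=x'_t=x_0$, $G_{t,h}=\Omega$ and $\mathcal G_t=\mathcal G_0$. Let $J$ have endpoints in $\kappa\mathbb Z$, with $v\le T$. Suppose that its length is a positive multiple of $h$ and is at most $\rho\le1$. Let $G_J$ be the intersection of the $G_{t,h}$ over the grid points of $J$. We claim that
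$$\mathbf E\big(\mathbf 1_{G_J}e^{cV_J(\bar x,x')/\rho}\mid\mathcal G_{u-h}\big)\le C.\tag{4.12}$$

By Hölder's inequality we may treat the three terms of (4.11) separately. For the first, use Bernstein's maximal inequality, the drift and bracket of $x$ over $J$ being $O(\rho)$ on $G_J$. For the other two we use the following fact, obtained by integrating in $\lambda$ against a Gaussian density: if $\mathbf E(\mathbf 1_Ge^{\lambda Y}\mid\mathcal G)\le e^{C\rho(|\lambda|+\lambda^2)}$ for all $\lambda$, then $\mathbf E(\mathbf 1_Ge^{cY^2/\rho}\mid\mathcal G)\le C$. The third term is then handled by (4.10) and Jensen's inequality.

For the second term, cut $J$ into blocks of length $h$. By Jensen's inequality, the average of $x'-\bar x$ over a block $J'$ satisfies (4.10), with indicator $\mathbf 1_{G_{J'}}$ and conditioning at time $\inf J'-h$. By Step 1, this indicator and its product with the average are measurable at time $\sup J'+h$. We can therefore condition successively along every third block. Hölder's inequality over the three resulting classes gives the hypothesis of the fact above for $Y=h^{-1}\int_J(x'-\bar x)$. This proves (4.12).

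The same splitting into three classes gives, for $l$ consecutive intervals of this kind,
$$\mathbf E\Big(\prod_{i\le l}\mathbf 1_{G_{J_i}}e^{cV_{J_i}(\bar x,x')/\rho}\Big)\le C^l.\tag{4.13}$$
For coordinates of $\xi$, this also holds under $\hat{\mathbb P}$. Indeed, let $v$ be the last endpoint; we may assume $v>0$. The integrand is $\mathcal F_{v-\kappa+h}$-measurable, and it vanishes unless the mass at that time is at most $N$. By Lemma 4.1(i), changing the measure costs at most a factor $N/m$.

Now set
$$Z_t=\Theta_{\lfloor t\rfloor}(\bar y,\bar\xi),\qquad Z'_t=\Theta_{\lfloor t\rfloor}(y',\xi').$$
For fixed $s$, the coordinates of $t\mapsto(Z_t(s),Z'_t(s))$ are the pairs $(\bar x,x')$ delayed by $\lceil s\rceil$. So $V_J(Z,Z')$ is at most the integral of $V_{J-\lceil s\rceil}(\bar x,x')$ over $s$ and over coordinates, against a measure of total mass $d+1$. Let $G_{<v}$ be the intersection of the $G_{t,h}$ over grid points $t<v$. By (4.13) and the inequalities of Jensen and Markov, for consecutive intervals as above contained in $[0,v)$ and $C$ large enough,
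$$\hat{\mathbb P}\Big(G_{<v},\ \sum_{i\le l}V_{J_i}(Z,Z')>C\rho\,(l+k)\Big)\le h^8.\tag{4.14}$$

Call $I=[v_0,v)\subset[0,T]$ *$k$-admissible* if its endpoints are multiples of $h$ and $h\le|I|\le1/k$. For $\rho\in\{h,2h,4h,\dots\}$ with $\rho<2|I|$, let $\mathcal P_\rho$ be the partition of $I$ into consecutive intervals of length $\rho$, the last one possibly shorter. It has at most $3|I|/\rho$ elements. Consider the property that, for all these $\rho$,
$$\max_{J\in\mathcal P_\rho}V_J(Z,Z')\le C_0\rho k\qquad\text{and}\qquad\sum_{J\in\mathcal P_\rho}V_J(Z,Z')\le C_0(|I|+\rho k).\tag{4.15}$$
Let $B_{k,I}\in\hat{\mathcal F}_{v+h}$ be the set where $G_{<v}$ holds and (4.15) fails. For a suitable constant $C_0$, at most $C/h$ applications of (4.14) give
$$\hat{\mathbb P}(B_{k,I})\le Ch^7.\tag{4.16}$$
By Lemma A.1, there is a constant $C_1$ such that, whenever (4.15) holds and $Z,Z'$ stay in $\mathbb H_{N+2}$ on $I$,
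$$\Big|\int_I\big(R(\lfloor t\rfloor,Z'_t)-R(\lfloor t\rfloor,Z_t)\big)dt\Big|\le C_1h\sqrt{k|I|}.\tag{4.17}$$

**Step 4.** We pass from a typical lineage to all lineages. Choose $c_0\in(0,1)$ with $2C_1\sqrt{c_0}\le\underline R/4$, and then an integer $j_0$ with $c_0\log j_0\ge2T$. Let $k_1$ be the integer part of $q/j_0$. Let $\Omega_q$ be the part of $\{N^*\le N\}$ on which, for every $k\in[k_1,q]$:

- **(a)** for all $t\in\mathbb T$, $G_{t,h}$ implies $|\xi'_t-\xi_t|\le h^{1/4}$;
- **(b)** for all $k$-admissible $I=[v_0,v)$ and all $u\in[v+2h,T^*]$, we have $X_u(B_{k,I})=0$.

We also remove the countably many null sets of Step 1.

By (4.10) and Jensen's inequality in $\iota$, we have $\mathbb E(\mathbf 1_{G_{t,h}}e^{c|\xi'_t-\xi_t|^2/h})\le C$. So (a) fails with probability at most $Cq2^{6q}\exp(-c2^{k_1/2})$. There are at most $Ch^{-2}$ admissible intervals for each $k$. By (4.2) and (4.16), (b) fails with probability at most $C\sum_{k\ge k_1}2^{-4k}$. Thus $\mathbb P(\Omega_q)\to\mathbb P(N^*\le N)$.

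**Step 5.** We conclude by a deterministic induction on $\Omega_q$, for $q$ large. For $k_1\le k\le q$, choose a multiple $\ell_k$ of $2^{-k_1}$ in $[c_0/2k,\,c_0/k]$. Set $v_{q+1}=0$ and $v_k=v_{k+1}+\ell_k$. Then $v_{k_1}\ge\frac{c_0}2\log j_0\ge T$. Define a nondecreasing function by
$$h(0)=2^{-q},\qquad h(t)=2^{-k}\quad\text{for }t\in(v_{k+1},v_k].$$
We prove by induction that $G_{t,h(t)}$ holds for all $t\in\mathbb T$. This is clear at $t=0$. Fix $t>0$, write $h=h(t)$, and assume the assertion at all earlier grid points. By (a),
$$|\xi'_s-\xi_s|\le h^{1/4}\qquad(s\in\mathbb T,\ s<t).\tag{4.18}$$
In particular, all arguments of $R$ before time $t$ lie in $\mathbb H_{N+2}$. We claim that for every $u\le T^*$ and $X_u$-a.e. $y$,
$$|S'_s-s|\le h/2\qquad\text{for all }s\in\mathbb T\text{ with }s\le t\wedge(u+h).\tag{4.19}$$

We prove (4.19) by a second induction, on $s$. Lemma 4.1(iv), Assumption 2.1 and the bound $|e'-\xi'|\le\kappa$ give
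$$\tau'_s-\tau_s=\int_0^s\big(R(\lfloor v\rfloor,Z'_v)-R(\lfloor v\rfloor,Z_v)\big)dv+O(\kappa^{1/3}),\qquad\kappa^{1/3}\le h^2.\tag{4.20}$$
Let $s_0$ be the largest multiple of $h$ not exceeding $(s-3h)^+$. The interval $[0,s_0)$ is the union of the nonempty intervals $I_k=[v_{k+1},v_k\wedge s_0)$. Each of them is $k$-admissible and satisfies
$$2^{-k}\le h,\qquad k|I_k|\le c_0,\qquad\sup I_k+2\cdot2^{-k}\le u .$$
By the first induction hypothesis and the monotonicity in Step 1, $G_{s',2^{-k}}$ holds at all grid points $s'<\sup I_k$. So (b) shows that (4.15), and hence (4.17), holds on $I_k$ for $X_u$-a.e. $y$. The part of the integral in (4.20) over $[0,s_0)$ is therefore bounded by
$$C_1\sqrt{c_0}\sum_{2^{-k}\le h}2^{-k}\le\underline Rh/4 .$$

The remaining interval $[s_0,s)$ has length at most $4h$. At grid points $s'<s$, the second induction hypothesis gives $|y'_{s'}-y_{s'}|\le Nh^{1/3}$. Together with (4.18), this bounds the integrand by $Ch^{1/4}$. Altogether
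$$\underline R\,|S'_s-s|\le|\tau'_s-\tau_s|\le\underline Rh/4+Ch^{5/4}.$$
Since $h\le2^{-k_1}$, the right side is at most $\underline Rh/2$ for $q$ large. This proves (4.19).

We now check $G_{t,h}$. The mass bound holds on $\Omega_q$. With $u=t+h$ and $s=t$, (4.19) gives $X_{t+h}(S'_t>t+h)=0$. For $u\le t-h$, take $s=\lfloor u+h\rfloor$. Then $S'_t\ge S'_s\ge u+h/2-\kappa\ge u$ for $X_u$-a.e. $y$. Hence $G_{t,h}$ holds, and the induction is complete.

The proposition follows from (a) and (4.19), with $\varepsilon_q=2^{-k_1/4}$. ∎

## Appendix A. A technical result on oscillating integrals

The proof below uses the classical dyadic decomposition of a Young integral, at the critical regularity.

**Lemma A.1.** *Let $h=2^{-k}$ and let $I$ be $k$-admissible. Let $Z,Z'$ be step functions which satisfy (4.15) and, on $I$, take values in a convex subset of a Hilbert space. Suppose that on this subset $|\nabla F|\le L$ and*
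$$|\nabla F(t,z)-\nabla F(s,z')|\le L|z-z'|+|\beta(t)-\beta(s)|,$$
*where $\beta$ is nondecreasing with total increase at most $L$. Then, with $C_1$ depending only on $C_0$ and $L$,*
$$\Big|\int_I\big(F(t,Z'_t)-F(t,Z_t)\big)dt\Big|\le C_1h\sqrt{k|I|}.$$

*Proof.* Write $\delta=Z'-Z$, $g_t=\nabla F(t,Z_t)$ and $V_J=V_J(Z,Z')$, and let $\beta(J)$ be the increment of $\beta$ over the closure of $J$. By Taylor's formula, the integral differs from $\int_I\langle g_t,\delta_t\rangle dt$ by at most
$$L\int_I|\delta_t|^2dt\le Lh\sum_{J\in\mathcal P_h}V_J\le Ch(|I|+hk)\le Chk|I|.$$

Put $\Sigma_\rho=\sum_{J\in\mathcal P_\rho}\langle g_{\inf J},\int_J\delta\rangle$. At the largest scale the partition is $\{I\}$, and (4.15) gives $|\Sigma_\rho|\le Ch\sqrt{k|I|}$.

To compare two successive scales, sum over the pairs $(J,J')$ of consecutive intervals of $\mathcal P_\rho$ whose union belongs to $\mathcal P_{2\rho}$. The Cauchy–Schwarz inequality and (4.15) give
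$$|\Sigma_\rho-\Sigma_{2\rho}|\le\sum_{(J,J')}\big(L\sqrt{V_J}+\beta(J)\big)\,h\sqrt{V_{J'}}\le Ch\big(|I|+\rho k+\sqrt{\rho k}\big).$$
At the finest scale we have $\int_J|\delta|\le h\sqrt{V_J}$. So the same bound, with $\rho=h$, holds for $|\int_I\langle g,\delta\rangle-\Sigma_h|$.

There are at most $k+1$ scales, and they form a geometric sequence bounded by $2|I|$. The sum of all the bounds is at most $Ch(k|I|+\sqrt{k|I|})$. Since $k|I|\le1$, the lemma follows. ∎
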